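\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\HP}{Hermite--Pad\'e}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RS}{\mathfrak{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\pt}{\mathfrak{p}}
\newcommand{\gen}{\mathfrak{g}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Asymptotics of Hermite--Pad\'e approximants for analytic functions with branch points in arbitrary position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study \HP\ approximation of types I and II to $p$ functions that are holomorphic at infinity and continue analytically outside a compact set of capacity zero. Assuming only a linear independence condition, we construct the $(p+1)$-sheeted Riemann surface conjectured by Nuttall. We prove that it governs the $n$th root asymptotics, the zero distribution and the convergence of the approximants along every ray of multi-indices. There is no restriction on the position of the branch points or on the genus. If the functions solve a differential system of order $p+1$ with regular singularities, we also obtain strong asymptotics along subsequences. The results apply to every position of two distinct pairs of branch points, a problem that Aptekarev, Kuijlaars and Van Assche treated in genus zero. The surface comes from a harmonic map into a Euclidean building.
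\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{\HP\ approximants and statement of the problem}

Let $f_1,\dots,f_p$ be holomorphic at infinity, let $\vec n=(n_1,\dots,n_p)\in\mathbb N^p$ and $|\vec n|=n_1+\dots+n_p$. The \emph{type II} problem asks for polynomials $P\not\equiv0$ and $Q^{(1)},\dots,Q^{(p)}$ with
\begin{equation}\label{II}
\deg P\le|\vec n|,\qquad R^{(j)}:=f_jP-Q^{(j)}=O(z^{-n_j-1}),\quad z\to\infty .
\end{equation}
The fractions $Q^{(j)}/P$ are the \HP\ approximants. The \emph{type I} problem asks for polynomials $B^{(0)},\dots,B^{(p)}$, not all zero, with
\begin{equation}\label{I}
\deg B^{(j)}<n_j\ \ (j\ge1),\qquad B^{(0)}+\sum_{j=1}^pB^{(j)}f_j=O(z^{-|\vec n|}).
\end{equation}
We consider multi-indices depending on $n\to\infty$ such that
\[
n_j/n\to c_j>0\quad(j=1,\dots,p),\qquad c_0:=-(c_1+\dots+c_p).
\]
For each $n$ we pick arbitrary solutions of \eqref{II} and \eqref{I} and mark them with the subscript $n$. Normality is not assumed. Our standing hypotheses are the following.
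\begin{itemize}
\item[(A1)] There is a compact set $A\subset\C$ of logarithmic capacity zero such that each $f_j$ continues meromorphically along every path in $X:=\C\setminus A$ that starts near infinity.
\item[(A2)] The functions $1,f_1,\dots,f_p$ are linearly independent over the field of single-valued meromorphic functions in $X$.
\end{itemize}
For $p=1$, condition (A2) says that $f_1$ is not single-valued.

Nuttall \cite{Nu} conjectured that the asymptotics are described by a $(p+1)$-sheeted Riemann surface. For finite $A$ and $\vec n=(n,\dots,n)$, the zeros of $P_n$ should have a limit distribution whose Cauchy transform is a branch of an algebraic function of order $p+1$. The strong asymptotics should come from a scalar boundary value problem on the surface of this function. The conjecture does not say how to find the surface.

\subsection{Earlier results}

For $p=1$ the weak asymptotics under (A1) and (A2) are Stahl's theorem \cite{St}; see Komlov \cite{Ko} for a correction of its existence part. Strong asymptotics for $p=1$ and branch points in general position are due to Aptekarev and Yattselev \cite{AY}. For $p\ge2$ and measures on the real line, the theory rests on the vector equilibrium problems of Gonchar and Rakhmanov \cite{GR}.

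Much less is known for complex branch points. Aptekarev, Kuijlaars and Van Assche \cite{AKV} considered two functions with two branch points each. They identified five families of positions that lead to a surface of genus zero, and proved weak and strong asymptotics for them by Riemann--Hilbert analysis. Curves of genus one and two for the same problem were studied in \cite{ATV}, where the construction of the surface in general is recorded as unsolved. Strong asymptotics for two symmetric overlapping real intervals were obtained in \cite{AVY}.

Potential-theoretic approaches to pairs of functions were proposed in \cite{Ap,RSu}. Rakhmanov \cite{Ra} found the zero distribution for any $p$ under an Angelesco condition, which requires the extremal cuts of different functions to be disjoint. Komlov, Palvelev, Suetin and Chirka \cite{KPSC} treated functions meromorphic on a given $(p+1)$-sheeted surface. Differential equations for semiclassical functions were used in \cite{MRS}. We know of no earlier result that gives the limit distribution for all positions of the branch points, even for two logarithms.

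\subsection{Main results, tools and structure of the paper}

Under (A1) and (A2) alone we construct the surface (Theorem~\ref{thm:geo}) and prove the weak asymptotics and convergence (Theorem~\ref{thm:weak} and Corollary~\ref{cor:conv}). This extends Stahl's theorem to all $p$ and proves the part of Nuttall's conjecture that concerns the zero distribution. For solutions of regular singular systems we prove strong asymptotics in every position (Theorem~\ref{thm:strong}). In non-critical positions, in any genus, we also find the exact local behaviour of the limit (Theorem~\ref{thm:sharp}). Section~\ref{sec:concl} lists what we do not prove.

We do not look for extremal cuts. We attach to each point $z$ a weighted flag in a space that contains all branches of the vector $(1,f_1,\dots,f_p)$, and we minimize the Dirichlet integral of this field of flags. The space of weighted flags has non-positive curvature, so the problem is convex.

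The analytic input is the theory of harmonic maps of Gromov and Schoen \cite{GS} and Korevaar and Schoen \cite{KS}, with the regularity theorem of Breiner, Dees and Mese \cite{BDM}. The link between harmonic maps into buildings, spectral curves and WKB asymptotics is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Our Lemma~\ref{lem:path} is a version of their argument on non-critical paths. The condition at infinity is modelled on Simpson's filtered local systems \cite{Si}, and the scalar problem \eqref{bvp} is an abelianization in the sense of \cite{GMN}. Lemma~\ref{lem:growth} uses a three-annulus argument in the style of Simon \cite{Sim}.

The results are stated in Section~\ref{sec:res}. Sections~\ref{sec:geo}, \ref{sec:weak} and \ref{sec:strong} contain the proofs of the geometrical results, the weak asymptotics and the strong asymptotics.

\section{Definitions and statements of the results}\label{sec:res}

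\subsection{Geometry of the problem}

For a simply connected domain $U\subset X$, let $K(U)$ be the field of meromorphic functions in $U$ that continue meromorphically along every path in $X$. Put $V(U)=K(U)^{p+1}$, with standard basis $e_0,\dots,e_p$ and dual basis $e_0^*,\dots,e_p^*$. For $z\in U$ we identify $V(U)$ with the space $V_z$ of germs at $z$. Every branch of
\[
f=(1,f_1,\dots,f_p)
\]
belongs to $V(U)$.

A \emph{filtration} of a vector space $V$ of dimension $p+1$ is a function $x:V\setminus\{0\}\to\mathbb R$ for which there is a basis $v_0,\dots,v_p$, called \emph{adapted}, with
\[
x\Big(\sum k_iv_i\Big)=\max\{x(v_i):k_i\ne0\}.
\]
The sublevel sets of $x$ form a flag. The numbers $x(v_i)$ form the \emph{spectrum} of $x$, which does not depend on the adapted basis. The dual filtration of $V^*$ is
\[
x^*(\ell)=\max\{-x(v):\ell(v)\neq0\}=\max\{-x(v_i):\ell(v_i)\ne0\}.
\]
Near infinity let $\xi$ be the filtration with adapted basis $f,e_1,\dots,e_p$ and values $c_0,c_1,\dots,c_p$, where $f$ is the initial branch.

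\begin{definition}\label{def:N}
A \emph{Nuttall structure} is a triple $(\RS,g,u)$ with the following properties.
\begin{itemize}
\item[(N1)] $\RS$ is a connected $(p+1)$-sheeted ramified covering of $X$. The function $g$ is harmonic on $\RS$ and bounded over bounded sets, and the sum of its branches is zero. The function $h=2\,\partial g/\partial z$ is holomorphic on $\RS$. The set $Z$, consisting of $A$ and the zeros of the discriminant of $h$, is compact, and $Z\setminus A$ is discrete.
\item[(N2)] $u$ assigns a filtration $u_z$ of $V_z$ to each $z\in\C\setminus Z$. Every such point lies in a disc $U$ with a basis $v_0,\dots,v_p$ of $V(U)$ such that
\begin{equation}\label{frame}
u_z\Big(\sum k_iv_i\Big)=\max\{g_i(z):k_i\neq0\},\qquad z\in U,
\end{equation}
where $g_0,\dots,g_p$ are the branches of $g$ over $U$.
\item[(N3)] $\sup_{v\ne0}\big|u_z(v)-\xi(v)\log|z|\big|$ is bounded as $z\to\infty$.
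\end{itemize}
A simply connected domain $U\subset\C\setminus Z$ with a basis satisfying \eqref{frame} is called a \emph{frame}.
\end{definition}

As an illustration, take Cauchy transforms of weights $w_1,w_2$ on two distant arcs, as in case I of \cite{AKV}. Off the arcs one uses the basis $f,e_1,e_2$. Across the first arc $f$ jumps by $w_1e_1$, so near this arc one uses the two branches of $f$ together with $e_2$. The two bases define the same filtration because $g_0<g_1$ on both sides of the arc. This is the inequality needed to open a lens.

\begin{theorem}\label{thm:geo}
Under {\rm(A1)} and {\rm(A2)} there is exactly one Nuttall structure for each choice of $c_1,\dots,c_p>0$. Near infinity the branches of $g$ satisfy $g_i=c_i\log|z|+O(1)$ after a suitable numbering.

If $A$ is finite, then $h$ satisfies an irreducible equation
\begin{equation}\label{alg}
h^{p+1}+\sum_{k=2}^{p+1}\frac{q_k(z)}{\Pi(z)^{k-1}}\,h^{p+1-k}=0,\qquad \Pi(z)=\prod_{a\in A}(z-a),
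\end{equation}
with polynomials $q_k$ of degree at most $(k-1)\deg\Pi-k$. On the compact surface of this equation, $h\,dz$ has purely imaginary periods, and its only poles are simple poles over infinity.
\end{theorem}

We write $g_{(0)}\le\dots\le g_{(p)}$ for the values of $g$ over $z$ in increasing order. Let $\Gamma\subset X$ be the set where two of them coincide. Locally in $X$ it is a finite union of analytic arcs.

\subsection{Weak asymptotics and convergence}

We regard the type II solution as a vector and the type I solution as a linear form:
\[
\PP_n=(P_n,Q_n^{(1)},\dots,Q_n^{(p)})=P_nf-\sum_{j=1}^pR_n^{(j)}e_j,\qquad \BB_n=\sum_{j=0}^pB_n^{(j)}e_j^* .
\]

\begin{theorem}\label{thm:weak}
Assume {\rm(A1)} and {\rm(A2)}. After multiplication of $\PP_n$ and $\BB_n$ by suitable constants,
\[
\frac1n\log|\ell(\PP_n)|\to u^*(\ell),\qquad \frac1n\log|\BB_n(v)|\to u(v)\qquad\text{in }L^1_{\rm loc}(U),
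\]
for every simply connected domain $U\subset X$ and all non-zero $\ell\in V(U)^*$ and $v\in V(U)$.
\end{theorem}

The choices $\ell=e_0^*$, $\ell=f_je_0^*-e_j^*$ and $v=e_j$ give the asymptotics of $P_n$, of every branch of $R_n^{(j)}$, and of $B_n^{(j)}$. The sheet that governs $P_n$ is the lowest one with $e_0^*(v_i)\neq0$. It need not be the lowest sheet, and this is how the domains of divergence found in \cite{AKV} appear here.

\begin{corollary}\label{cor:conv}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item The function $u^*(e_0^*)$ extends subharmonically to $\C$, and
\[
\frac1n\sum_{P_n(z)=0}\delta_z\stackrel{*}{\to}\lambda:=\frac1{2\pi}\Delta u^*(e_0^*).
\]
The measure $\lambda$ has mass $|c_0|$ and compact support in $\Gamma\cup Z$. Near infinity $\int(x-z)^{-1}d\lambda(x)$ is a branch of $h$.
\item In each component of $\C\setminus(\Gamma\cup Z)$, each sequence $Q_n^{(j)}/P_n$ converges in capacity, at a geometric rate, either to $\infty$ or to a meromorphic function.
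\item Let $\Omega$ be the component of $\{z\in\C\setminus Z:g_{(0)}<g_{(1)}\}$ that surrounds infinity. Each $f_j$ has a single-valued meromorphic continuation to $\Omega$. For every $\epsilon>0$, the part of a compact subset of $\Omega$ where
\[
\frac1n\log\Big|f_j-\frac{Q_n^{(j)}}{P_n}\Big|>g_{(0)}-g_{(1)}+\epsilon
\]
has capacity tending to zero.
\end{enumerate}
\end{corollary}

\subsection{Strong asymptotics}\label{sec:strongres}

In this subsection $A$ is finite, $\vec n=(n,\dots,n)$, and (A2) holds. We also assume that $f$ solves a system
\begin{equation}\label{ode}
v'=\mathcal M(z)\,v,
\end{equation}
where $\mathcal M$ is a rational matrix of order $p+1$ with poles in $A$, and all singular points, including infinity, are regular singular. Now $\RS$ denotes the compact surface. At a point $b\in Z\cup\{\infty\}$ we use the local variable $\zeta=z-b$ or $\zeta=1/z$.

We show in Section~\ref{sec:sectors} that $\C\setminus Z$ is covered by finitely many frames whose bases consist of solutions of \eqref{ode}. Each of them is a disc or a sector with vertex in $Z\cup\{\infty\}$. Fix such a covering. In each frame choose holomorphic functions $\Phi_i$ with $|\Phi_i|=e^{g_i}$ and $\prod_i\Phi_i=1$. On a component of the intersection of two frames, with the sheets numbered alike, we have
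\[
v_j=\sum_iT_{ij}\tilde v_i,\qquad \tilde\Phi_i=\chi_i\Phi_i,
\]
with constants $T_{ij}$ and $|\chi_i|=1$. Suppose that all $\chi_i^n$ converge along a subsequence, with limits $\chi_i^*$. The \emph{scalar boundary value problem} asks for holomorphic functions $\Psi_0,\dots,\Psi_p$ in each frame such that
\begin{equation}\label{bvp}
\tilde\Psi_i=T_{ii}\,\chi_i^*\,\Psi_i .
\end{equation}
A solution $\Psi$ is a section of a flat line bundle on $\RS$ punctured over $Z\cup\{\infty\}$. It takes the place of the Szeg\H o function.

\begin{theorem}\label{thm:strong}
There are a number $N$, depending only on $f$, and a normalization of the vectors $\PP_n$ with the following property. Every sequence of indices has a subsequence along which the $\chi_i^n$ converge and
\begin{equation}\label{strong}
\PP_n=\sum_{i=0}^p\Phi_i^{-n}\big(\Psi_i+o(1)\big)\,v_i
\end{equation}
locally uniformly in every frame. Here $\Psi$ solves \eqref{bvp}, is $O(|\zeta|^{-N})$ in the sectors, and has at most $N$ zeros over $\C\setminus Z$.
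\end{theorem}

The first coordinate of \eqref{strong} gives $P_n$, both on and off $\Gamma$. Off $\Gamma\cup Z$ one term dominates. There the zeros of $P_n$ can only approach the zeros of a fixed function $e_0^*(v_i)$ or the at most $N$ zeros of $\Psi$.

\begin{definition}
The Nuttall structure is \emph{non-critical} if the following hold.
\begin{enumerate}
\item For each $b\in Z$, the function $g$ takes different values at different points over $b$.
\item $\RS$ is unramified over infinity, and the $p$ finite limits of $g_j-\log|z|$ there are different.
\item Each ramification point joins two sheets. It is a pole of $h$ if it lies over $A$, and $dh\ne0$ there otherwise.
\end{enumerate}
\end{definition}

In the non-critical case let $\pt$ be a point of $\RS$ over $b\in Z\cup\{\infty\}$. In a sector at $b$, let $I$ be the set of the one or two sheets that meet at $\pt$. Let $J$ be the set of the remaining sheets on which $g$ is smaller near $b$. Write $v_I$ and $v_J$ for the exterior products of the corresponding basis vectors, and put
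\[
\delta_\pt=|\zeta|^{\epsilon_\pt}\,\frac{\|v_J\wedge v_I\|}{\|v_J\|},\qquad
\epsilon_\pt=\begin{cases}1/2,&\pt\text{ is a ramification point},\\ -1,&g(\pt)=+\infty,\\ 0,&\text{otherwise}.\end{cases}
\]
The norms are Euclidean, and $v_\emptyset=1$.

\begin{theorem}\label{thm:sharp}
Suppose in addition that $\mathcal M(z)=\sum_{a\in A}\mathcal M_a/(z-a)$ and that the structure is non-critical. Let $\gen$ be the genus of $\RS$. Then every limit $\Psi$ in \eqref{strong} satisfies
\begin{equation}\label{ends}
\delta_\pt\,|\Psi_i|^{|I|}=O(1),\qquad i\in I,
\end{equation}
at each point $\pt$ over $Z\cup\{\infty\}$. More precisely, the left-hand side is comparable to $|\zeta|^{k_\pt}$ with an integer $k_\pt\ge0$. If $\pt$ is counted as a zero of order $k_\pt$, then $\Psi$ has exactly $\gen$ zeros on $\RS$.

If this divisor is non-special, which is always so for $\gen\le1$, then $\Psi$ is the only solution of \eqref{bvp} and \eqref{ends} up to a constant factor. For $\gen=0$ one can take all $\chi_i=1$, and with a suitable normalization \eqref{strong} holds for the full sequence.
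\end{theorem}

\subsection{Two functions with two branch points each}

Let $p=2$ and $A_j=\{a_j,b_j\}$ with $A_1\ne A_2$. Suppose that $f_j$ continues along every path in $\C\setminus A_j$ and is not single-valued. We check (A2) for $A=A_1\cup A_2$. A simple loop around a point of $A_1\setminus A_2$ leaves $f_2$ unchanged. It changes $f_1$, because together with a large circle it generates the fundamental group of $\C\setminus A_1$. So in a relation with single-valued coefficients the coefficient of $f_1$ vanishes, and then the other two vanish as well. Hence Theorems~\ref{thm:geo} and \ref{thm:weak} and Corollary~\ref{cor:conv} hold for \emph{every} position of the branch points.

Now take
\[
f_j(z)=\frac1{2\pi i}\int_{a_j}^{b_j}\frac{w_j(x)\,dx}{x-z},\qquad w_j(x)=(x-a_j)^{\alpha_j}(x-b_j)^{\beta_j},\quad \alpha_j,\beta_j>-1 .
\]
This includes the logarithms. The function $(z-a_j)(z-b_j)(f_j'-f_jw_j'/w_j)$ has no jump, has removable singularities at $a_j$ and $b_j$, and is bounded at infinity. It is therefore constant, so $f$ solves a system \eqref{ode} of the form required in Theorem~\ref{thm:sharp}. Thus Theorem~\ref{thm:strong} holds for every position and Theorem~\ref{thm:sharp} for every non-critical one.

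\section{Proof of the geometrical results}\label{sec:geo}

After a dilation we may assume that $A\subset\{|z|<1/2\}$ and that $f$ is holomorphic for $|z|>1/2$.

The continuations of $f$ span $V_z$. Otherwise their annihilator would be a non-zero subspace invariant under monodromy. Its reduced echelon basis is unique, hence single-valued, and this contradicts (A2).

In this section we use only three facts about $V$. It is a local system of vector spaces spanned by the continuations of $f$. The filtration $\xi$ is locally constant and single-valued for $|z|>1/2$. Its spectrum is $c_0,\dots,c_p$, and $\xi(f)=c_0$.

\subsection{The space of filtrations and harmonic maps}

Let $\mathcal B=\mathcal B(V)$ be the set of filtrations whose spectrum has sum zero. Any two filtrations have a common adapted basis. In such a basis put
\[
\langle x,y\rangle=\sum_i x(v_i)y(v_i),\qquad |x|^2=\langle x,x\rangle,\qquad d(x,y)^2=\sum_i\big(x(v_i)-y(v_i)\big)^2 .
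\]
The metric space $\mathcal B$ is the Euclidean cone over the Tits building of $SL(V)$. It is a complete CAT(0) space and a Euclidean building. Its apartments are the sets of filtrations with a given adapted basis; see \cite{KL,Co}.

The function $x\mapsto x(v)$ is $1$-Lipschitz, and so is each member of the ordered spectrum. The function $x\mapsto\langle x,\xi\rangle$ is concave and $|\xi|$-Lipschitz, because $-\langle x,\xi\rangle/|\xi|$ is the Busemann function of the ray $t\xi$.

We use the following results.
\begin{itemize}
\item[(H1)] (\cite[Chapters 1 and 2]{KS}.) The $L^2$ maps from a plane domain into a complete CAT(0) space form a complete CAT(0) space. The Dirichlet integral $\int|\nabla u|^2$ is conformally invariant, lower semicontinuous on this space, and convex along its geodesics. For a real Lipschitz function $\phi$ one has $|\nabla(\phi\circ u)|\le\operatorname{Lip}(\phi)|\nabla u|$. Maps with equal traces can be glued, and local minimizers are locally Lipschitz.
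\item[(H2)] (\cite[Theorem 1.1]{BDM}; \cite{GS} for locally finite buildings.) Let $u$ be a local minimizer with values in a Euclidean building, not necessarily locally finite. The points with no neighbourhood mapped into a single apartment form a closed set of Hausdorff codimension two.
\item[(H3)] (See \cite{Ba}.) In a complete CAT(0) space, a decreasing sequence of non-empty bounded closed convex sets has a common point.
\end{itemize}
We also use two classical facts on removable sets.
\begin{itemize}
\item[(R1)] A closed set of zero length does not disconnect a domain. It is removable for locally Lipschitz subharmonic functions and for locally bounded holomorphic functions.
\item[(R2)] A compact set of capacity zero is removable for functions with finite Dirichlet integral and for square integrable holomorphic functions. It is removable for subharmonic functions that are bounded above or have finite Dirichlet integral.
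\end{itemize}

Write $m(x)=\max_vx(v)$.

\begin{lemma}\label{lem:stab}
There are $C,\epsilon>0$ such that $\langle x,\xi\rangle\le C\big(m(x)-x(f)\big)-\epsilon|x|$ for all $x\in\mathcal B$.
\end{lemma}

\begin{proof}
Take a common adapted basis with $\xi(v_i)=c_i$. Then $v_0$ is a multiple of $f$. Put $d_i=m(x)-x(v_i)\ge0$ and $c_*=\min_{j\ge1}c_j$. Since $\sum c_i=0$ and $\sum d_i=(p+1)m(x)$,
\[
\langle x,\xi\rangle=-\sum_ic_id_i\le(|c_0|+c_*)\,d_0-c_*(p+1)\,m(x).
\]
Finally $|x|\le2p\,m(x)$, because the spectrum has sum zero.
\end{proof}

\subsection{The extremal problem}

Analytic continuation acts by isometries on the spaces $\mathcal B(V_z)$ and fixes the zero filtration. So these spaces form a flat bundle over $X$. Let $\mathcal H$ be the space of its sections $u$ with $\int|u|^2\,d\mu<\infty$, where $\mu$ is spherical area. It is a complete CAT(0) space.

For $|z|\ge1$ write $z=e^{t+i\theta}$, and let $[\,\cdot\,]_t$ denote the mean over the circle $|z|=e^t$. If $u$ has finite Dirichlet integral over bounded parts of $X$, put $\beta=\langle u,\xi\rangle$ and
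\[
F_t(u)=\frac1{2\pi}\int_{X\cap\{|z|<e^t\}}|\nabla u|^2-2[\beta]_t+|\xi|^2t,\qquad t\ge0 .
\]
With gradients taken in the variables $(t,\theta)$,
\[
F_t=F_0+\int_0^t[H]_s\,ds,\qquad H=|\nabla u|^2-2\,\partial_t\beta+|\xi|^2 .
\]
Since $|\partial_t\beta|\le|\xi|\,|\nabla u|$, we have
\begin{equation}\label{Hpos}
H\ge\big(|\nabla u|-|\xi|\big)^2,\qquad H\ge\big(\partial_t\beta/|\xi|-|\xi|\big)^2 .
\end{equation}
Thus $F_t$ increases with $t$. Put $F=\lim_{t\to\infty}F_t$, and $F=+\infty$ for all other sections. Each $F_t$ is convex, hence so is $F$. The model section $\rho_z=(\log^+|z|)\,\xi$ has $F(\rho)=0$.

\begin{lemma}\label{lem:min}
The functional $F$ has a minimizer $u$. It satisfies
\begin{equation}\label{apriori}
\int_0^\infty\big[(|\nabla u|-|\xi|)^2\big]_t\,dt<\infty,\qquad \big[d(u,\rho)^2\big]_t\le C(1+t)^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be any section with $F(u)\le0$. The constants below do not depend on $u$. Let $E$ be the Dirichlet integral of $u$ over $X\cap\{|z|<1\}$.

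Choose continuations $f^{[0]}=f,f^{[1]},\dots,f^{[p]}$, along paths in the closed unit disc, that form a basis at $z=1$. On the unit circle cut at $1$ we have $m(u)=\max_ku(f^{[k]})$. The functions $u(f^{[k]})$ are branches of one real function on the universal covering, and its gradient is at most $|\nabla u|$. The Poincar\'e and trace inequalities on a fixed bounded connected part of the covering of $X\cap\{|z|\le1\}$ give
\[
[m(u)-u(f)]_0\le C\sqrt E .
\]
By Lemma~\ref{lem:stab},
\[
0\ge F_0(u)\ge\frac{E}{2\pi}-C\sqrt E+2\epsilon\,[\,|u|\,]_0 .
\]
So $E$, $[\,|u|\,]_0$ and $|F_0(u)|$ are bounded, and therefore $\int_0^\infty[H]_t\,dt\le C$. By (R2) and the Poincar\'e inequality, $|u|$ is bounded in $L^2$ of the unit disc and of the unit circle. Integration along rays, \eqref{Hpos} and the Cauchy--Schwarz inequality now give
\[
[\,|u|^2]_t^{1/2}\le|\xi|t+C(1+\sqrt t),\qquad [\beta]_t\ge|\xi|^2t-C(1+\sqrt t).
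\]
As $d(u,\rho)^2=|u|^2-2t\beta+|\xi|^2t^2$, we obtain \eqref{apriori}.

It follows that $F$ is bounded below and that the convex sets $\{F\le a\}$, $a\le0$, are bounded in $\mathcal H$. They are also closed. Indeed, along a convergent sequence in such a set the Dirichlet integrals over each disc are bounded. Hence the traces of $\beta$ on circles converge, and each $F_t$ is lower semicontinuous along the sequence. Now (H3) gives a minimizer.
\end{proof}

A change of $u$ inside a small disc in $X$ changes $F$ only through the Dirichlet integral. So $u$ is a local minimizer, and it is locally Lipschitz. Let $S\subset X$ be its singular set from (H2); it has zero length. Near a point of $X\setminus S$ the map $u$ takes values in an apartment, which is a Euclidean space. Thus \eqref{frame} holds there with harmonic functions $g_0,\dots,g_p$ of sum zero. Their values form the spectrum of $u_z$. By Baire's theorem and analyticity, their germs are determined by $u$ up to order.

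\subsection{The Riemann surface}

\emph{Bounds for $u$.} The function $m(u)$ is locally Lipschitz and equals $\max g_i$ off $S$. By (R1) it is subharmonic in $X$, and by (R2) it extends subharmonically over $A$. So the spectrum of $u$ is bounded on bounded sets.

For $|z|>1$ put $\psi(z)=\max_v\big(u_z(v)-\rho_z(v)\big)$. The maximum may be taken over a basis adapted to $\xi$, so $\psi$ is subharmonic by the same argument. We have $0\le\psi\le d(u,\rho)$. By \eqref{apriori} the convex function $[\psi]_t$ is $o(t)$, hence non-increasing. The sub-mean value inequality shows that $\psi$ is bounded near infinity. In a common adapted basis the differences $u_z(v_i)-\rho_z(v_i)$ are bounded above and have sum zero. So they are bounded, and (N3) holds.

\emph{The equation for $h$.} Put $h_i=2\,\partial g_i/\partial z$ and $\mathcal Q(h,z)=\prod_i(h-h_i(z))$. The coefficients of $\mathcal Q$ are holomorphic in $X\setminus S$ and locally bounded in $X$. By (R1) they are holomorphic in $X$. The function $\sum|h_i|^2=|\nabla u|^2$ is therefore subharmonic in $X$. By \eqref{apriori} its integrals over the annuli $R<|z|<4R$ are bounded. Hence $h_i=O(1/z)$, and the roots have Puiseux expansions $h_i=\gamma_i/z+\cdots$ at infinity. Integrating along a ray that avoids $S$, we get $g_i=\Re\gamma_i\log|z|+O(1)$ on this ray. By (N3) the numbers $\Re\gamma_i$ are $c_0,\dots,c_p$ in some order.

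\emph{Irreducibility.} Consider a monic factor of $\mathcal Q$, of positive degree, over the field of meromorphic functions in $X$. The sum of its roots is holomorphic in $X$, square integrable near $A$, and $O(1/z)$ at infinity. By (R2) it vanishes. So the numbers $\Re\gamma_i$ belonging to this factor have sum zero, and one of them must be $c_0$, the only negative one. Since $c_0$ occurs only once, $\mathcal Q$ is irreducible.

Let $\RS$ be the connected surface of $\mathcal Q$. The discriminant of $\mathcal Q$ is meromorphic at infinity and is not identically zero, so $Z$ is as in (N1). Over $X\setminus(S\cup Z)$ each root $h_i$ belongs to exactly one germ $g_i$. This defines a harmonic function $g$ there, with $dg=\Re(h\,dz)$. Near any point of $\RS$, the difference $g-\Re\int h\,dz$ is locally constant off a closed set of zero length, hence constant. So $g$ extends harmonically to $\RS$, and (N1) holds. By continuity the values of $g$ form the spectrum of $u_z$ for all $z\in X$. In particular, (N3) gives $g_i=c_i\log|z|+O(1)$.

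Suppose that $A$ is finite. Since $\sum|h_i|^2$ is subharmonic and integrable near $a\in A$, we have $h_i=o(1/|z-a|)$. This gives \eqref{alg}. The bounded function $g$ extends harmonically to the points over $A$, and the statements about $h\,dz$ follow.

\subsection{Construction of the frames}

It remains to prove (N2) at the points of $S\setminus Z$. Say that a basis $v=(v_i)$ \emph{represents $u$ at $z$} if \eqref{frame} holds at that point. The following rule is immediate from the definition.
\begin{itemize}
\item[(T)] Let $v$ represent $u$ at $z$. Another basis $\tilde v=vT$, that is $\tilde v_j=\sum_iT_{ij}v_i$, represents $u$ at $z$ if and only if $T_{ij}=0$ whenever $g_i(z)>g_j(z)$. These matrices form a group.
\end{itemize}

\begin{lemma}\label{lem:path}
Continue $V$ and the branches $g_i$ along a path in $X\setminus(S\cup Z)$. Suppose that each difference $g_i-g_j$, $i\neq j$, has at most one zero on the path. Then some basis represents $u$ along the whole path. Moreover, every basis that represents $u$ at both endpoints does so along the whole path.
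\end{lemma}

\begin{proof}
Cover the parameter interval $[0,1]$ by finitely many overlapping intervals, each with a representing basis. It suffices to combine a basis $v$ that works on $[0,t]$ with a basis $\tilde v=vT$ that works on $[t,t']$. Because of the overlap we may assume that the values $g_i$ at $t$ are distinct. Number them in increasing order, so that $T$ is upper triangular.

Call a pair $i<j$ \emph{early} if $g_i\le g_j$ on $[0,t]$, and \emph{late} otherwise. For a late pair the only zero of $g_i-g_j$ comes before $t$, so $g_i\le g_j$ on $[t,1]$. Write $T=T^-T^+$ with upper triangular factors, where $T^+$ has unit diagonal and the off-diagonal entries of $T^-$ and $T^+$ sit at early and late pairs respectively. The entries are found one after another, in order of increasing $j-i$. By (T), the basis $vT^-=\tilde v(T^+)^{-1}$ works on $[0,t']$. This proves the first claim.

Let $v$ work along the whole path and let $vT$ work at both ends. If $T_{ij}\ne0$, then $g_i\le g_j$ at both ends. A point with $g_i>g_j$ would force two zeros, so $g_i\le g_j$ throughout. Now apply (T).
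\end{proof}

Let $z_0\in\C\setminus Z$. The numbers $h_i(z_0)$ are distinct, so there is a direction $\nu$ in which no $g_i-g_j$ has zero derivative at $z_0$. In a small disc around $z_0$, these differences are strictly monotone along every polygonal path whose sides have directions close to $\nu$.

Choose points $z^\pm\notin S$ in this disc, very close to $z_0\pm\epsilon\nu$. The radial projections of $S$ from $z^\pm$ have measure zero. Hence the path $[z^-,z]\cup[z,z^+]$ avoids $S$ for almost every $z$ near $z_0$. By Lemma~\ref{lem:path}, some basis represents $u$ at $z^-$ and $z^+$, and this basis represents $u$ at all these points $z$. By continuity it represents $u$ in a neighbourhood of $z_0$.

So $S\subset Z$ and (N2) holds. This proves Theorem~\ref{thm:geo} except for uniqueness, which is proved in the next section.

\section{Proof of the weak asymptotics}\label{sec:weak}

In this section $(\RS,g,u)$ is any Nuttall structure. We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}. A sequence that is locally uniformly bounded above in a domain either tends to $-\infty$ locally uniformly, or has a subsequence that converges in $L^1_{\rm loc}$ and almost everywhere to a subharmonic function. In the second case, Hartogs' lemma bounds the sequence from above on compact sets by any continuous majorant of the limit, up to $o(1)$.

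\subsection{Proof of Theorem~\ref{thm:weak}}

Normalize $\PP_n$ by $\max_{|z|=1}\|\PP_n\|=1$. By \eqref{II} and the maximum principle,
\begin{equation}\label{BW}
\|\PP_n(z)\|\le|z|^{|\vec n|},\qquad |R_n^{(j)}(z)|\le C|z|^{-n_j},\qquad |z|\ge1 .
\end{equation}
Cover $\C\setminus Z$ by countably many frames that are discs. We may shrink the discs and rescale the $v_i$ so that the dual bases have holomorphic entries. In each frame write $\PP_n=\sum_iy_{n,i}v_i$. The functions
\[
\phi_{n,i}=\frac1n\log|y_{n,i}|+g_i
\]
are subharmonic or identically $-\infty$, and they are locally uniformly bounded above. From any sequence of indices we extract a subsequence along which each $\phi_{n,i}$ converges almost everywhere to a function $\phi_i$ that is subharmonic or identically $-\infty$.

\emph{Step 1: the maximum of the $\phi_i$ is constant.} On the intersection of two frames let $v_j=\sum_iT_{ij}\tilde v_i$, so that $\tilde y_{n,i}=\sum_jT_{ij}y_{n,j}$. The $T_{ij}$ are meromorphic functions that do not depend on $n$. Hence
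\begin{equation}\label{trans}
\tilde\phi_i\le\max_{j:\,T_{ij}\ne0}\big(\phi_j+g_i-g_j\big).
\end{equation}
This holds almost everywhere, and then everywhere, since both sides are subharmonic or $-\infty$. By (T), $g_i\le g_j$ when $T_{ij}\ne0$. So $\max\tilde\phi_i\le\max\phi_i$, and by symmetry equality holds. Thus $W=\max_i\phi_i$ is well defined in $\C\setminus Z$.

The function $W$ is not identically $-\infty$. Otherwise $\frac1n\log\|\PP_n\|\to-\infty$ almost everywhere, which the normalization and the compactness theorem exclude. So $W$ is subharmonic.

Suppose that $\PP_n=\sum_ka_{n,k}\hat v_k$ in some other fixed basis. The vector $v_i$ can occur in the expansion of $\hat v_k$ only if $g_i\le u(\hat v_k)$. Therefore, almost everywhere,
\[
W\le\max_k\Big(\limsup_{n\to\infty}\frac1n\log|a_{n,k}|+u(\hat v_k)\Big).
\]
With the standard basis, this and (N1) show that $W$ is bounded above on bounded sets. With the basis $f,e_1,\dots,e_p$, the estimates \eqref{BW} and (N3) show that $W$ is bounded above near infinity. The set $Z$ has capacity zero. So $W$ extends to a subharmonic function in $\C$ that is bounded above, and it is constant.

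\emph{Step 2: every $\phi_i$ equals $W$.} By the maximum principle, in a given frame either $\phi_i\equiv W$ or $\phi_i<W$ everywhere. The first alternative holds for at least one $i$.

Suppose that $\tilde\phi_i\equiv W$. Evaluate \eqref{trans} at a point of the intersection where the values $g_j$ are distinct. All terms with $j\ne i$ are smaller than $W$ there, so $\phi_i=W$ at this point and hence $\phi_i\equiv W$. Thus the points of $\RS$ over $\C\setminus Z$ at which the first alternative holds form a non-empty set that is open and closed. This part of $\RS$ is connected, so $\phi_i\equiv W$ for all frames and all $i$.

\emph{Step 3: conclusion.} We have $\ell(\PP_n)=\sum_i\ell(v_i)y_{n,i}$. At almost every point the $g_i$ are distinct, so one term dominates exponentially. Hence
\begin{equation}\label{aelim}
\frac1n\log|\ell(\PP_n)|\to W+u^*(\ell)\qquad\text{almost everywhere}.
\end{equation}
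Locally we can clear the poles of $\ell$ by a polynomial factor. The compactness theorem then gives convergence in $L^1_{\rm loc}(U)$.

In particular $\frac1n\log\|\PP_n\|\to W-g_{(0)}$, and this limit is continuous in $X$. By Hartogs' lemma and the maximum principle, the maxima over the unit circle converge. So $W=\min_{|z|=1}g_{(0)}$, which does not depend on the subsequence. After multiplication of $\PP_n$ by $e^{-nW}$ we obtain the type II statement for the full sequence.

For type I, normalize by $\max_{|z|=1}\|\BB_n\|=1$. By \eqref{I}, for $|z|\ge1$,
\[
\|\BB_n(z)\|\le|z|^{|\vec n|},\qquad |\BB_n(e_j)|\le|z|^{n_j}\ \ (j\ge1),\qquad |\BB_n(f)|\le C|z|^{-|\vec n|}.
\]
The dual bases of the frames satisfy \eqref{frame} for $u^*$ and $-g$, and (N3) holds for $u^*$ and $\xi^*$. Steps 1--3 apply to $\BB_n\in V^*$, with the basis dual to $f,e_1,\dots,e_p$ near infinity. Since $u^{**}=u$, the theorem follows. \qed

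\medskip
\emph{Uniqueness in Theorem~\ref{thm:geo}.} Apply \eqref{aelim} to two Nuttall structures and the same sequence $\PP_n$. It shows that the two dual filtrations differ by a constant. Both spectra have sum zero, so the constant vanishes. The filtration $u$ determines the germs of $g$, and these determine $\RS$. \qed

\subsection{Proof of Corollary~\ref{cor:conv}}

(1) The functions $\frac1n\log|P_n|$ are subharmonic in $\C$. So they converge in $L^1_{\rm loc}(\C)$ to a subharmonic extension of $u^*(e_0^*)$, and their Laplacians converge too. The limit is harmonic off $\Gamma\cup Z$. Near infinity, (N3) shows that $f$ spans the lowest subspace of $u$. Since $e_0^*(f)=1$, the limit there is the harmonic function $-g_{(0)}=|c_0|\log|z|+O(1)$. This gives the support, the mass and the Cauchy transform of $\lambda$. No mass is lost at infinity, because $\deg P_n\le|\vec n|$.

(2) If subharmonic functions converge in $L^1_{\rm loc}$ to a harmonic function, their Riesz masses tend to zero locally. By Cartan's lemma they then converge in capacity on compact sets. Off $\Gamma\cup Z$ every $u^*(\ell)$ is harmonic, so Theorem~\ref{thm:weak} holds there in capacity.

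In a component of this set, number the branches in increasing order. Let $i$ be the least index with $e_0^*(v_i)\neq0$. If $e_j^*(v_k)\ne0$ for some $k<i$, then $u^*(e_j^*)>u^*(e_0^*)$, and $Q_n^{(j)}/P_n\to\infty$. Otherwise put $\varphi=e_j^*(v_i)/e_0^*(v_i)$. Then $u^*(e_j^*-\varphi e_0^*)<u^*(e_0^*)$, and $Q_n^{(j)}/P_n\to\varphi$. By (T), neither the alternative nor $\varphi$ depends on the frame. In both cases the rate is geometric.

(3) In $\Omega$ the lowest subspace of $u$ is a locally constant line, spanned by $f$ near infinity. Its vector with first coordinate $1$ is a single-valued continuation of $f$. So $u^*(e_0^*)=-g_{(0)}$, which is harmonic in $\Omega$. The form $f_je_0^*-e_j^*$ vanishes on $f$, so $u^*(f_je_0^*-e_j^*)\le-g_{(1)}$. Apply Cartan's lemma to $P_n$, and Hartogs' lemma to $R_n^{(j)}$ after clearing the poles of $f_j$. \qed

\section{Proof of the strong asymptotics}\label{sec:strong}

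We now work under the assumptions of Section~\ref{sec:strongres}.

\subsection{Frames near the singular points}\label{sec:sectors}

By (A2), the continuations of $f$ span the complex vector space of solutions of \eqref{ode}. So Section~\ref{sec:geo} applies to this local system, with $\xi=-p$ on $\C f$ and $\xi=1$ elsewhere. A basis of solutions is also a basis of $V(U)$. By (T), the resulting frames define compatible filtrations of $V(U)$. Property (N3) persists, since it can be checked in a common adapted basis. We get a Nuttall structure, which by uniqueness is the one in Theorem~\ref{thm:geo}. Thus its frames can be chosen to consist of solutions.

Fix $b\in Z\cup\{\infty\}$. The residues of $h\,dz$ are integers. So near each point over $b$ there is a meromorphic function $\Phi$ with $|\Phi|=e^g$. Normalize it so that its branches are $\Phi_i=\zeta^{s_i}(d_i+o(1))$ with integers $s_i$ and $d_i>0$. Then $\prod\Phi_i=1$. Another choice of the $\Phi_i$ only multiplies them by unimodular constants, which does not affect Theorem~\ref{thm:strong}.

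For $i\ne j$ there are two possibilities. Either $|g_i-g_j|$ is bounded away from zero near $b$, and we put $\alpha_{ij}=0$. Or there is a Puiseux expansion
\[
\log(\Phi_i/\Phi_j)=\kappa_{ij}\,\zeta^{\alpha_{ij}}+\cdots,\qquad \kappa_{ij}\ne0,\quad \alpha_{ij}>0 .
\]
Call a direction \emph{critical} if $\Re(\kappa_{ij}\zeta^{\alpha_{ij}})=0$ on it for some pair. Cover a punctured disc $0<|\zeta|\le e^{-t_0}$ by closed sectors $\Sigma_k$ in cyclic order. We require that only neighbours meet, that they overlap in sectors free of critical directions, and that each $\Sigma_k$ contains at most one critical direction.

Take $t_0$ large. Then each $g_i-g_j$ has at most one zero on each circular arc across $\Sigma_k$. On the overlaps, and so on the edges,
\begin{equation}\label{gap}
|g_i-g_j|\ge\epsilon|\zeta|^{\alpha_{ij}} .
\end{equation}
By Lemma~\ref{lem:path}, some basis $v^k$ of solutions represents $u$ on the outer arc of $\Sigma_k$. The order of the $g_i$ is constant along each edge, so by (T) and Lemma~\ref{lem:path} this basis represents $u$ on both edges. By the second part of that lemma it represents $u$ on every arc across $\Sigma_k$. So each sector is a frame. Finitely many discs cover the rest of $\C\setminus Z$.

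In each frame write
\[
\PP_n=\sum_i\Phi_i^{-n}Y_{n,i}\,v_i,\qquad Y_n=(Y_{n,0},\dots,Y_{n,p}).
\]
On the intersection of two frames,
\begin{equation}\label{Ytrans}
\tilde Y_{n,i}=\sum_jT_{ij}\,(\tilde\Phi_i/\Phi_j)^n\,Y_{n,j}.
\end{equation}
By (T), these matrices and their inverses are bounded uniformly in $z$ and $n$.

\subsection{A growth estimate}

Write $\zeta=e^{-t+i\theta}$, and let $Y_n^k$ be the vector $Y_n$ in $\Sigma_k$. Let $m_n(t)$ be the maximum of $\log\|Y_n^k\|$ over all $k$ and all points of $\Sigma_k$ with $|\zeta|=e^{-t}$.

\begin{lemma}\label{lem:growth}
There are constants $L$ and $N_1$ such that, for all large $n$,
\[
m_n(t)\le\max_{t_0\le s\le t_0+2L}m_n(s)+N_1(t-t_0),\qquad t\ge t_0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: growth for fixed $n$.} There is $M_0$, independent of $n$, such that
\begin{equation}\label{fixedn}
m_n(t)\le M_0t+C_n .
\end{equation}
For finite $b$ this holds because the singularity is regular, so the inverse of the matrix $(v_0^k,\dots,v_p^k)$ has at most power growth. At infinity $v_0^k$ is a multiple of $f$. There we also use $\PP_n=P_nf-\sum R_n^{(j)}e_j$ and \eqref{II}, together with $\Phi_0=O(z^{-p})$ and $\Phi_j=O(z)$.

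\emph{Step 2: approximate convexity.} For each $r>0$ there is $C(r)$, independent of $n$, such that
\begin{equation}\label{convex}
m_n(t)\le\tfrac12\big(m_n(t-r)+m_n(t+r)\big)+C(r),\qquad t\ge t_0+r .
\end{equation}
Indeed, on overlaps the functions $\log\|Y_n^k\|$ differ by at most a constant $C_1$. Choose smooth functions $\vartheta_k(\theta)\le0$ that equal $-C_1-1$ near the edges of $\Sigma_k$, such that at every angle at least one of them vanishes. For a large constant $C_2$, the function
\[
\max_k\big(\log\|Y_n^k\|+\vartheta_k\big)+C_2t^2
\]
is subharmonic, because no term attains the maximum near an edge of its own sector. Its maximum over $\theta$ is convex in $t$ and differs from $m_n(t)+C_2t^2$ by a bounded amount. This gives \eqref{convex}.

\emph{Step 3: no maxima away from the transition scales.} For each positive value $\alpha$ among the $\alpha_{ij}$ put $t_\alpha=(\log n)/\alpha$. We claim that there are $M>M_0$ and $L$ with the following property. Let $n\ge L$, let $q$ be an integer, and let $t\ge t_0+L$ be at distance at least $L$ from all $t_\alpha$. Then $m_n(s)-(M+q)s$ does not attain its maximum over $[t-L,t+L]$ at $s=t$.

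Suppose that this fails for a given $M$ and a sequence $L\to\infty$. Multiply $Y_n^k$ by $\zeta^q$, substitute $\zeta=e^{-t}\eta$, and normalize so that the maximum of the norm on $|\eta|=1$ is $1$. A subsequence converges to holomorphic vectors $Y^k(\eta)$ in the full open sectors, with
\[
\|Y^k(\eta)\|\le|\eta|^{-M}.
\]
They are not all zero, since every point of the unit circle is interior to some sector and the norms on overlaps are comparable.

We may assume that each $t-t_\alpha$ tends to $+\infty$ or to $-\infty$. Consider an off-diagonal entry $T_{ij}(\Phi_i/\Phi_j)^n$ in \eqref{Ytrans}. If $\alpha_{ij}>0$ and $t-t_{\alpha_{ij}}\to+\infty$, it tends to $T_{ij}$. In all other cases it tends to $0$, by (T) and \eqref{gap}. The diagonal entries are $T_{ii}$. So the $Y^k$ are related by constant invertible matrices, taken from a finite list that does not depend on $M$.

Therefore $Y^1$ continues analytically around the origin, with monodromy $e^{2\pi i\Lambda}$, where $\Lambda$ belongs to a fixed finite list. Write $Y^1=\eta^\Lambda\sum_{l\in\mathbb Z}a_l\eta^l$. Integration over circles shows that $r^{\Lambda+l+M}a_l$ is bounded for $0<r<\infty$. Choose $M>M_0$ so that no matrix $\Lambda+l+M$ has a purely imaginary eigenvalue. Then all $a_l$ vanish. This contradiction proves the claim.

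\emph{Step 4: a weighted maximum.} Choose an integer $q_0$ with $q_0L/2>C(2L)$, and consider the increasing concave function
\[
\omega_n(t)=Mt+q_0\sum_\alpha\min(t,t_\alpha).
\]
By \eqref{fixedn}, $m_n-\omega_n$ attains its maximum over $[t_0,\infty)$ at some point $t^*$. Suppose that $t^*>t_0+2L$. By Step 3, $t^*$ lies within distance $L$ of some $t_\alpha$. Then
\begin{align*}
m_n(t^*)-\tfrac12\big(m_n(t^*-2L)+m_n(t^*+2L)\big)
&\ge\omega_n(t^*)-\tfrac12\big(\omega_n(t^*-2L)+\omega_n(t^*+2L)\big)\\
&\ge q_0L/2 ,
\end{align*}
which contradicts \eqref{convex}. So $t^*\le t_0+2L$. The slopes of $\omega_n$ are bounded independently of $n$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:strong}}

Remove from $\C$ the discs $|\zeta|<e^{-t_0-2L}$ at all points of $Z\cup\{\infty\}$, and call the remaining compact set $\mathcal K$. Normalize $\PP_n$ so that the supremum of $\|Y_n\|$ over $\mathcal K$ and over all frames is $1$. By Lemma~\ref{lem:growth} and \eqref{Ytrans}, the $Y_n$ are locally uniformly bounded in each frame, and they are $O(|\zeta|^{-N_1})$ in the sectors, uniformly in $n$.

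Pass to a subsequence along which the $\chi_i^n$ converge and $Y_n\to\Psi$ locally uniformly in all frames. This is \eqref{strong}. The limit is not identically zero, since each point of $\mathcal K$ is interior to a frame and the norms in different frames are comparable.

If $i\ne j$ and $T_{ij}\neq0$, then $g_i-g_j$ is a non-constant harmonic function that is at most $0$ on an open intersection. It is therefore negative there. So the off-diagonal terms in \eqref{Ytrans} tend to zero, and $\Psi$ solves \eqref{bvp}. Since $\RS$ is connected, no $\Psi_i$ vanishes identically.

In each frame put
\[
\Theta=\det(v_0,\dots,v_p)\prod_i\Psi_i .
\]
We have $\det T=\prod T_{ii}$ and $\prod\chi_i^*=1$. So $\Theta$ does not depend on the frame, up to a sign from the numbering of the sheets. Thus $\Theta^2$ is holomorphic in $\C\setminus Z$. It has power growth at $Z\cup\{\infty\}$, with exponents that depend only on $f$. It is therefore a non-zero rational function of bounded degree, and the number of zeros of $\Psi$ is bounded. \qed

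\subsection{Proof of Theorem~\ref{thm:sharp}}

Fix $\pt$ over $b$, and let $w$ be a local parameter at $\pt$. Continuation around $\pt$ multiplies $\Psi$ by a constant, and $\Psi$ has power growth. So $\Psi$ is a complex power of $w$ times a meromorphic function. In particular, the $|\Psi_i|$ with $i\in I$ are comparable near $b$.

Let $E_J$ and $E_{J\cup I}$ be spanned by the vectors $v_i(z)$ with indices in $J$ and in $J\cup I$. Near $b$ they are members of the flag of $u$, so they are single-valued. Their Pl\"ucker vectors $v_J$ and $v_J\wedge v_I$ have power growth, so each is a power of $\zeta$ times a meromorphic vector. Hence $E_J$ and $E_{J\cup I}$ extend over $b$ as holomorphic subbundles of the trivial bundle.

Choose a holomorphic bundle map $\varpi$ from the trivial bundle onto $E_{J\cup I}/E_J$ that extends the quotient map. The section $\sigma_n=\varpi\PP_n$ is holomorphic near $b$ if $b$ is finite. On a small circle around $b$,
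\begin{equation}\label{sigma}
\sigma_n=\sum_{i\in I}\Phi_i^{-n}Y_{n,i}\,\varpi v_i+\cdots .
\end{equation}
The omitted terms come from higher sheets. Together with their derivatives they are exponentially small compared with $\min_{i\in I}|\Phi_i|^{-n}$. Note also that the exterior product of the $\varpi v_i$, $i\in I$, has norm comparable to $\|v_J\wedge v_I\|/\|v_J\|$.

\emph{Unramified points.} Let $I=\{i\}$. If $b$ is finite, then $\Phi_i^n\sigma_n$ is holomorphic in the disc and tends to $\Psi_i\,\varpi v_i$ on the circle. So this limit extends holomorphically over $b$.

On the lowest sheet over infinity take $\varpi v=e_0^*(v)f$. The same argument applies, since $\Phi_0^nP_n$ is holomorphic at infinity. On the other sheets over infinity $\varpi f=0$, so $\sigma_n=O(z^{-n-1})$, and the argument applies to $z\Phi_i^n\sigma_n$. In each case $\delta_\pt|\Psi_i|$ is comparable to the modulus of a holomorphic function of $\zeta$ that is not identically zero.

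\emph{Ramification points.} Let $I=\{i,j\}$. Put $D=d/dz-\mathcal M$ if $b\notin A$, and $D=\zeta\,(d/dz-\mathcal M)$ if $b\in A$. The poles of $\mathcal M$ are simple, so $D$ maps holomorphic sections to holomorphic sections. It annihilates the vectors of the frames, so it acts on $E_{J\cup I}/E_J$. The function $\Phi_i\Phi_j$ is holomorphic at $b$. Hence
\[
\frac1n(\Phi_i\Phi_j)^n\;\sigma_n\wedge D\sigma_n
\]
is holomorphic in the disc. By \eqref{sigma} it converges on the circle to
\[
(h_i-h_j)\,\Psi_i\Psi_j\;\varpi v_i\wedge\varpi v_j,
\]
multiplied by $\zeta$ if $b\in A$. So this limit extends holomorphically over $b$. The structure is non-critical, so $|h_i-h_j|$ is comparable to $|\zeta|^{1/2}$ if $b\notin A$ and to $|\zeta|^{-1/2}$ if $b\in A$. In both cases the norm of the limit is comparable to $\delta_\pt|\Psi_i|^2$. This proves \eqref{ends}, with integer orders $k_\pt\ge0$.

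\emph{The number of zeros.} The product of the quotients $\|v_J\wedge v_I\|/\|v_J\|$ over all points above $b$ is $|\det(v_0,\dots,v_p)|$. By the Riemann--Hurwitz formula there are $2\gen+2p$ ramification points. Let $\Pi_*$ be the monic polynomial whose zeros are their projections, counted with multiplicity. Then $\Theta^2\Pi_*$ is a polynomial, and its order at each finite point is twice the number of zeros of $\Psi$ over that point.

Let $k_\infty$ be the number of zeros of $\Psi$ over infinity. There $|\Theta|$ is comparable to $|z|^{-p-k_\infty}$. So $\Theta^2\Pi_*$ has degree $2\gen-2k_\infty$, and $\Psi$ has exactly $\gen$ zeros.

\emph{Uniqueness.} If $\hat\Psi$ also satisfies \eqref{bvp} and \eqref{ends}, then $\hat\Psi/\Psi$ is meromorphic on $\RS$, with poles bounded by the divisor of zeros of $\Psi$. It is constant if this divisor is non-special. For $\gen=0$ the function $\exp\int h\,dz$ is rational on $\RS$, so we can take all $\chi_i=1$. Then all limits are proportional. Prescribing the value of one $Y_{n,i}$ at one point makes the full sequence converge. \qed

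\section{Conclusion}\label{sec:concl}

Nuttall's surface exists and determines the weak asymptotics under the hypotheses of Stahl's theorem, for any number of functions and any ray of multi-indices with positive components. The case distinctions of \cite{AKV} are replaced by one convex extremal problem.

The strong asymptotics are less complete.
\begin{itemize}
\item They are proved for diagonal indices and for solutions of regular singular systems of order $p+1$, not for all functions satisfying (A1) and (A2).
\item In critical positions Theorem~\ref{thm:strong} places $\Psi$ in a space of bounded dimension but does not single it out. We have not proved that non-critical positions are generic.
\item In its five genus zero cases, \cite{AKV} remains more precise. It gives the error $O(1/n)$ and allows weights that are analytic only in suitable domains around the arcs.
\end{itemize}

\begin{thebibliography}{99}
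\bibitem{Ap} A.~I. Aptekarev, Asymptotics of Hermite--Pad\'e approximants for a pair of functions with branch points, \emph{Dokl. Math.} 78 (2008).
\bibitem{AKV} A.~I. Aptekarev, A.~B.~J. Kuijlaars, W. Van Assche, Asymptotics of Hermite--Pad\'e rational approximants for two analytic functions with separated pairs of branch points (case of genus 0), arXiv:0708.0946.
\bibitem{ATV} A.~I. Aptekarev, D.~N. Toulyakov, W. Van Assche, Hyperelliptic uniformization of algebraic curves of the third order, arXiv:1411.6788.
\bibitem{AVY} A.~I. Aptekarev, W. Van Assche, M.~L. Yattselev, Hermite--Pad\'e approximants for a pair of Cauchy transforms with overlapping symmetric supports, \emph{Comm. Pure Appl. Math.} 70 (2017); arXiv:1505.03993.
\bibitem{AY} A.~I. Aptekarev, M.~L. Yattselev, Pad\'e approximants for functions with branch points: strong asymptotics of Nuttall--Stahl polynomials, \emph{Acta Math.} 215 (2015), 217--280.
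\bibitem{Ba} M. Ba\v c\'ak, \emph{Convex Analysis and Optimization in Hadamard Spaces}, De Gruyter, 2014.
\bibitem{BDM} C. Breiner, B.~K. Dees, C. Mese, Harmonic maps into Euclidean buildings and non-Archimedean superrigidity, arXiv:2408.02783.
\bibitem{Co} C. Cornut, Filtrations and buildings, \emph{Mem. Amer. Math. Soc.} 266 (2020); arXiv:1411.5567.
\bibitem{GMN} D. Gaiotto, G.~W. Moore, A. Neitzke, Spectral networks, \emph{Ann. Henri Poincar\'e} 14 (2013), 1643--1731.
\bibitem{GR} A.~A. Gonchar, E.~A. Rakhmanov, On the convergence of simultaneous Pad\'e approximants for systems of functions of Markov type, \emph{Trudy Mat. Inst. Steklov} 157 (1981), 31--48.
\bibitem{GS} M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992), 165--246.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
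\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, Harmonic maps to buildings and singular perturbation theory, \emph{Comm. Math. Phys.} 336 (2015), 853--903.
\bibitem{KL} B. Kleiner, B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, \emph{Publ. Math. IH\'ES} 86 (1997), 115--197.
\bibitem{Ko} A. Komlov, Existence of a ``maximal'' domain of meromorphy for an analytic function outside a polar compact set, arXiv:2608.26497.
\bibitem{KPSC} A.~V. Komlov, R.~V. Palvelev, S.~P. Suetin, E.~M. Chirka, Hermite--Pad\'e approximants for meromorphic functions on a compact Riemann surface, \emph{Russian Math. Surveys} 72 (2017), 671--706.
\bibitem{KS} N.~J. Korevaar, R.~M. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993), 561--659.
\bibitem{MRS} A. Mart\'{\i}nez-Finkelshtein, E.~A. Rakhmanov, S.~P. Suetin, Asymptotics of type I Hermite--Pad\'e polynomials for semiclassical functions, arXiv:1502.01202.
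\bibitem{Nu} J. Nuttall, Asymptotics of diagonal Hermite--Pad\'e polynomials, \emph{J. Approx. Theory} 42 (1984), 299--386.
\bibitem{Ra} E.~A. Rakhmanov, Zero distribution for Angelesco Hermite--Pad\'e polynomials, \emph{Russian Math. Surveys} 73 (2018); arXiv:1712.07055.
\bibitem{RSu} E.~A. Rakhmanov, S.~P. Suetin, The distribution of the zeros of the Hermite--Pad\'e polynomials for a pair of functions forming a Nikishin system, \emph{Sb. Math.} 204 (2013), 1347--1390.
\bibitem{Sim} L. Simon, Isolated singularities of extrema of geometric variational problems, in \emph{Harmonic Mappings and Minimal Immersions}, Lecture Notes in Math. 1161, Springer, 1985.
\bibitem{Si} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990), 713--770.
\bibitem{St} H. Stahl, The convergence of Pad\'e approximants to functions with branch points, \emph{J. Approx. Theory} 91 (1997), 139--204.
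\end{thebibliography}

\end{document}
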